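\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
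\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[H\"ormander's theorem for the Levi equation]{H\"ormander's theorem \\ for the Levi curvature equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35H20; Secondary 32V25, 35B65, 53C17}


\begin{abstract}
We prove that a Lipschitz graph in $\C^2$ with smooth Levi curvature is smooth near each point of finite type. The same holds for the Levi mean curvature in every dimension, if the graph is pseudoconvex or of class $C^1$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper we prove a regularity theorem of H\"ormander type for Lipschitz solutions of the Levi curvature equation. The prescribed curvature may be any smooth function: it may vanish and it may change sign. Nondegeneracy is assumed only through the bracket condition at one point, written in a form which makes sense for a Lipschitz graph.

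Let us first recall the problem. Precise definitions are in Section \ref{prel}. The complex tangent space of a graph
\[
M=\{(z,t+is)\in\C^n\times\C:\ s=u(z,t)\}
\]
is spanned by $2n$ real vector fields $X_a=\p_a+\alpha_a(Du)\p_t$. The graph has Levi mean curvature $K$ when $u$ solves an equation of the form
\begin{equation}\label{intro}
\sum_{a,b=1}^{2n}\gamma^{ab}(Du)X_aX_bu=f(z,t,u,Du),
\end{equation}
where $(\gamma^{ab})$ is positive definite and $f$ is a positive multiple of $K$. This equation is elliptic at no point. The missing direction has to be recovered from the commutators $[X_a,X_b]$, which are multiples of $\p_t$ with coefficients given by the Levi form. For smooth vector fields this is the situation of H\"ormander's theorem \cite{H1}. Here, however, the vector fields depend on the solution. The existence theory for Levi equations, see \cite{ST,DM}, produces Lipschitz viscosity solutions, and for these the $X_a$ are just bounded and measurable.

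The main known result is due to Citti, Lanconelli and Montanari \cite{CLM}: in $\C^2$, Lipschitz solutions are smooth if $K$ is smooth and never vanishes. In that case the first commutator spans the missing direction. If $K$ has zeros of first order, Citti and Montanari \cite{CM2} proved smoothness for solutions which are already of class $C^{2,\alpha}$. The general nonlinear theory of Xu \cite{X} starts from still more derivatives. In higher dimension, $C^{2,\alpha}$ solutions with nonvanishing curvature are studied in \cite{CM1}, while for the determinant of the Levi form there are nonsmooth solutions \cite{GLM}. The regularity problem in higher dimension is described as open in \cite{Mo}.

Zeros of $K$ lead to nonsmooth vector fields of higher step. Montanari and Morbidelli \cite{MM1} extended the ball-box theorem of Nagel, Stein and Wainger \cite{NSW} to vector fields of any step, under essentially Lipschitz conditions on the commutators, and they illustrated it with Levi vector fields of step three. See also \cite{BBP} and \cite{MM2}. To apply these results to \eqref{intro} one must know in advance that $u$ has several derivatives. In \cite{MM2} the Levi equation is given as a reason for seeking a theory of vector fields which are not even $C^1$.

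In this paper we start from Lipschitz solutions and allow any step. We say that a point of $M$ is of \emph{finite type} if, for some $m$ and $c>0$, no holomorphic graph $w=h(z)$ of degree at most $m$ through that point stays within distance $cr^m$ of $M$ over a ball of small radius $r$. For a smooth graph this is the form of H\"ormander's condition found by Bloom and Graham \cite{BG}. Our main result, Theorem \ref{main}, is the following.

\smallskip
\emph{Let $u$ be a Lipschitz viscosity solution with smooth Levi mean curvature. Assume that $n=1$, or that one side of $M$ is pseudoconvex, or that $u\in C^1$. Then $u$ is $C^\infty$ near every point of finite type.}
\smallskip

Finite type can often be read from $K$ alone, see Proposition \ref{onK}. For example, in $\C^2$ every Lipschitz solution is smooth if $K=K(z)$ has no zero of infinite order. This extends the theorem of \cite{CLM} from step two to every step.

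For $n\ge2$ and a general Lipschitz solution we prove less, namely Theorem \ref{generic}. The complex tangent space is always continuous, and there is an open dense set on which $M$ is locally either smooth or foliated by complex hypersurfaces. This needs no assumption on $K$ other than smoothness. We do not know whether the three alternative assumptions in the main theorem can be removed, see Remark \ref{limits}.

The proof does not estimate commutators. We split $Du$ into the complex tangent space and the slope $u_t$. The first is shown to be continuous by barrier arguments, in which Ladyzhenskaya and Ural'tseva's convex functions of the gradient \cite{LU} are combined with holomorphic functions of $w$. For the slope we blow up $M$ along boxes bent by holomorphic polynomials. The limit contains no complex hypersurface. We then prove a propagation principle in the spirit of Bony \cite{Bo}, for continuous vector fields, which shows that the largest and the smallest limit values of $u_t$ are both approached near every point of the blow-up. On the other hand the blow-up has regular points. Hence the two values coincide. Once the slope is almost constant, an iteration of the kind used in \cite{CC,Sa} approximates $M$ by a polynomial model at every point and scale. This yields a ball-box theorem and a subelliptic estimate whose constants involve no derivative of the vector fields. We use one deep result from complex analysis, the foliation theorem of Shcherbina and Chirka \cite{Sh,Ch}.

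\medskip
\noindent{\bf Plan of the paper.}
Section \ref{prel} contains notation and the statement of an approximation result. In Section \ref{cont} we prove that the vector fields are continuous. Section \ref{ballbox} contains the ball-box theorem and the estimates for graphs close to a rigid one. The regularity theorems are proved in Section \ref{reg}. Section \ref{examples} gives examples, and Section \ref{approx} the proof of the approximation result.

\section{Preliminaries and notation}\label{prel}

We write $w=t+is$ and $x=(z,t)\in\C^n\times\R$. Let $u$ be a real Lipschitz function on a domain $\Omega\subset\C^n\times\R$ and let $M=\{s=u(x)\}$. Functions on $M$ are regarded as functions of $x$; in particular $w=t+iu(x)$. We put $T=\p_t$ and
\begin{equation}\label{fields}
v=\arctan u_t,\qquad A_j=\frac{2iu_{z_j}}{1-iu_t},\qquad Z_j=\p_{z_j}+\tfrac12A_jT .
\end{equation}
Then $Z_jw=A_j$, $\bar Z_jw=0$ and $Z_ju=A_j/2i$. The complex tangent space of $M$ is $\{dw=A\cdot dz\}$. The Euclidean gradient $Du$ and the pair $(A,v)$ are smooth functions of each other. We write $Z_j=\frac12(X_j-iX_{n+j})$ with $X_a=\p_a+\alpha_aT$, identify $\alpha$ with the form $\Re(A\cdot dz)$, and put $\nabla=(X_1,\dots,X_{2n})$. Repeated indices are summed.

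If $u$ is smooth, its Levi form is the Hermitian matrix $\ell_{j\bar k}=2\cos v\,D^2u(Z_j,\bar Z_k)$. Applying $\bar Z_k$ to $(1-iu_t)A_j=2iu_{z_j}$ we get
\begin{equation}\label{levi}
\bar Z_kA_j=ie^{iv}\ell_{j\bar k},\qquad [Z_j,\bar Z_k]=-i\cos v\,\ell_{j\bar k}T .
\end{equation}
Also $[Z_j,Z_k]=0$. For another function $\phi$ we write $A[\phi]$ and $\ell[\phi]$. We consider equations
\begin{equation}\label{eq}
g^{j\bar k}(z,A)\,\ell_{j\bar k}=K(z,w),
\end{equation}
where $K$ is smooth and real and $g$ is smooth, Hermitian and positive definite. The \emph{Levi mean curvature equation} is the case
\begin{equation}\label{mean}
g^{j\bar k}=\frac1{n\sqrt{1+|A|^2}}\Big(\delta_{jk}-\frac{\bar A_jA_k}{1+|A|^2}\Big).
\end{equation}
For $n=1$ it is the Levi curvature equation of \cite{CLM}, up to normalization. Other matrices $g$ will come from changes of variables.

A Lipschitz function $u$ is a \emph{viscosity solution} of \eqref{eq} if $g^{j\bar k}(z,A[\phi])\ell_{j\bar k}[\phi]\ge K$ at every point where a smooth $\phi$ touches $u$ from above, and the opposite inequality holds where $\phi$ touches from below, see \cite{CIL}.

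\begin{definition}[Finite type]\label{type}
Let $m\ge2$. The point $x_0=(z_0,t_0)$ is of \emph{type at most $m$} if there is $c>0$ such that
\[
\sup_{|z-z_0|\le r}\dist\big((z,h(z)),M\big)\ge cr^m
\]
for all small $r$ and all holomorphic polynomials $h$ of degree at most $m$ with $h(z_0)=w(x_0)$. It is of \emph{finite type} if this holds for some $m$.
\end{definition}

\subsection*{Flat graphs}
A \emph{leaf} is a holomorphic graph $w=h(z)$, over some domain of $\C^n$, contained in $M$. We say that $u$ is \emph{foliated near $x_0$} if, for some $\rho>0$, every point close to $x_0$ lies on a leaf defined for $|z-z_0|<\rho$. We say that $u$ is \emph{flat} in an open set if, in that set, $\ell[\phi]\ge0$ wherever a smooth $\phi$ touches $u$ from above and $\ell[\phi]\le0$ wherever it touches from below.

\begin{theorem}[Shcherbina, Chirka]\label{chirka}
If $u$ is flat in a neighborhood of $x_0$, then it is foliated near $x_0$.
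\end{theorem}

Let us explain how this follows from the literature. By \cite[Theorem 4.1.25]{H2}, an open set which is not pseudoconvex contains, near some boundary point, one side of a smooth hypersurface through that point whose Levi form has a negative eigenvalue. So, if $u$ is flat over a ball $B$, both components of $(B\times i\R)\setminus M$ are pseudoconvex. The theorem of \cite{Sh} ($n=1$) and \cite{Ch} (any $n$) states that, for a continuous graph over a convex domain with this property, every point lies on a holomorphic graph which is contained in $M$ and closed in $M$. Finally, $|\p h|$ is bounded by the Lipschitz constant of $u$ on every leaf, so that the closed leaves near $x_0$ are defined over a fixed ball.

\subsection*{Frames}
A \emph{frame} centered at $x_0$ is a triple $(h,r,\delta)$, where $r,\delta>0$ and $h$ is holomorphic with $h(z_0)=w(x_0)$. It defines coordinates
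\[
z=z_0+r\zeta,\qquad w=h(z)+\delta\omega,\qquad \tau=\Re\omega,
\]
in which $M$ is the graph of $\wt u(\zeta,\tau)=\delta^{-1}\{u(z,\Re h(z)+\delta\tau)-\Im h(z)\}$. We have
\[
\wt v=v,\qquad \wt A=\frac r\delta(A-\p h),\qquad \wt X_a=rX_a,\qquad \wt\ell=\frac{r^2}\delta\,\ell .
\]
Therefore $\wt u$ solves \eqref{eq} with the data
\begin{equation}\label{scaled}
\wt g=g\Big(z,\p h(z)+\frac\delta r\wt A\Big),\qquad \wt K=\frac{r^2}\delta K\big(z,h(z)+\delta\omega\big).
\end{equation}
Put $\CC=\{|\zeta|<1,\ |\tau|<1\}$. The \emph{box} $Q$ of the frame is the set which corresponds to $\CC$, and $\frac12Q$ corresponds to $\frac12\CC$.

\subsection*{Regularized solutions}
We call $u$ a \emph{limit solution} of \eqref{eq} if it is the locally uniform limit of smooth solutions $u_\nu$ with data $(g_\nu,K_\nu)$, where $Du_\nu$ is locally bounded uniformly in $\nu$ and $(g_\nu,K_\nu)\to(g,K)$ in $C^\infty_\loc$. We call $(u_\nu)$ an \emph{approximating sequence}. Limit solutions are viscosity solutions. The converse holds after adding a variable.

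\begin{proposition}\label{regular}
Let $u$ be a Lipschitz viscosity solution of \eqref{eq}, \eqref{mean}. Then, near any point, $\wh u(z,z_{n+1},t)=u(z,t)$ is a limit solution of the equation in $n+1$ variables with data $\wh g=\operatorname{diag}(g,1)$ and $\wh K=K$.
\end{proposition}

The proof is given in Section \ref{approx}.

\subsection*{Two elementary lemmas}
The letters $C$ and $c$ denote large and small positive constants. They depend on the dimension, on the Lipschitz constant $L$ of $u$ and on bounds for the data. Further dependence is shown by a subscript.

\begin{lemma}\label{contact}
Let $u$ be a Lipschitz viscosity solution and let $h$ be holomorphic for $|z-z_1|\le\rho\le1$, with $|\p h|\le C$ and $|u(z,\Re h)-\Im h|\le\delta\le\rho$. If $\delta$ is small compared with the distance of the points $(z,\Re h(z))$ from $\p\Omega$, then
\[
\inf_{|z-z_1|\le\rho}|K(z,h(z))|\le C\delta\rho^{-2}.
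\]
\end{lemma}

\begin{proof}
In the coordinates $(z,w-h(z))$ we have $|\wt u|\le\delta+L|\tau|$. Let
\[
\psi=(L+1)\sqrt{\tau^2+\delta^2}+(L+4)\delta|z-z_1|^2\rho^{-2}
\]
on the set $|z-z_1|\le\rho$, $|\tau|\le(L+4)\delta$. Then $\psi-\wt u$ is at least $(L+3)\delta$ on the boundary and at most $(L+2)\delta$ at the center, so it has an interior minimum. Since $|A[\psi]|\le C\delta/\rho$ and $\psi_{\tau\tau}\le C/\delta$, we have $|\ell[\psi]|\le C\delta\rho^{-2}$. Hence $K(z,h(z))\le C\delta\rho^{-2}$ at some point. Using $-\psi$ we get $K(z,h(z))\ge-C\delta\rho^{-2}$ at some point. The conclusion follows by continuity.
\end{proof}

\begin{lemma}\label{loops}
Let $\alpha=\alpha(z)$ be a continuous real form independent of $t$, and let $f\in L^2_\loc$ solve $\p_af+T(\alpha_af)=0$ for all $a$. Then $f$ is constant near every point $(z_1,t_1)$ such that $z_1$ is in the support of $d\alpha$.
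\end{lemma}

\begin{proof}
After mollifying in $t$, the equations show that $f$ is $C^1$. It is then constant along the curves on which $dt=\alpha$. Any small ball around $z_1$ contains a triangle with $\oint\alpha\ne0$. Shrinking the triangle, and joining it to any point of the ball, we see that $f$ is invariant under an interval of translations in $t$. So $Tf=0$, and then $\p_af=0$.
\end{proof}

\section{Continuity of the vector fields}\label{cont}

In the first two subsections $u$ is a smooth solution of \eqref{eq} in the Euclidean ball $B_1(x_0)$. The constants depend only on $n$ and on a number $L$ such that $|Du|\le L$, $L^{-1}\le g\le L$ and $\|g\|_{C^1}+\|K\|_{C^1}\le L$.

\subsection{The differentiated equation}
Let
\[
\LL=\tfrac12g^{j\bar k}(Z_j\bar Z_k+\bar Z_kZ_j)=\gamma^{ab}X_aX_b .
\]
The real symmetric matrix $\gamma^{ab}(z,A)$ is uniformly positive. By \eqref{levi} and \eqref{eq},
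\begin{equation}\label{Lf}
\LL f=g^{j\bar k}D^2f(Z_j,\bar Z_k)-\tfrac12K\sin v\,Tf .
\end{equation}
If $\Phi(z,w)$ is holomorphic, then $\bar Z_k\Phi=0$, and therefore
\begin{equation}\label{hol}
\LL\Phi=\tfrac i2Ke^{iv}\Phi_w,\qquad \LL|\Phi|^2=g^{j\bar k}Z_j\Phi\,\overline{Z_k\Phi}+2\Re(\bar\Phi\LL\Phi).
\end{equation}

Put $U=Du$ and $H=\nabla U$. Let a dot denote the derivative along a coordinate direction. From \eqref{fields},
\begin{equation}\label{Adot}
\dot A_j=\frac{2i}{1-iu_t}Z_j\dot u .
\end{equation}
Thus $|DA|+|\ell|\le C|H|$: every derivative of $A$ is controlled by horizontal derivatives of $U$. Write \eqref{eq} as $g^{j\bar k}D^2u(Z_j,\bar Z_k)=K/(2\cos v)$ and differentiate. The derivative of $1/\cos v$ is $\sin v\,T\dot u$, which produces the last term of \eqref{Lf}. We get
\begin{equation}\label{diff}
\LL\dot u=\frac{\dot K-\dot g^{j\bar k}\ell_{j\bar k}}{2\cos v}-\Re\big(g^{j\bar k}\dot A_j\bar Z_ku_t\big).
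\end{equation}
By \eqref{Adot}, there is a vector $b$, the same for all components of $U$, such that
\begin{equation}\label{drift}
|\LL U-b\cdot\nabla U|\le C(1+|H|),\qquad |b|\le C|H| .
\end{equation}
Finally, the divergence of $X_a$ is $T\alpha_a=O(|H|)$. So, for $\phi$ with compact support,
\begin{equation}\label{parts}
\Big|\int\phi\,\LL f+\int\gamma^{ab}X_af\,X_b\phi\Big|\le C\int(1+|H|)|\phi||\nabla f| .
\end{equation}

\begin{lemma}\label{convex}
Let $\Psi$ be a quadratic polynomial with bounded coefficients and $D^2\Psi\ge\s I>0$. If $\lambda\ge C_\s$, then $E=e^{\lambda\Psi(U)}$ satisfies
\begin{equation}\label{sub}
\LL E\ge\lambda E\big(c\s|H|^2+c\lambda|\nabla\Psi(U)|^2-C_\s\big).
\end{equation}
In particular there is a function $G$ with $0\le G\le C$ and $\LL G\ge|H|^2-C$. Moreover, $\int_{B_{1/2}(x_0)}|H|^2\le C$.
\end{lemma}

\begin{proof}
By \eqref{drift}, $\LL\Psi(U)\ge c\s|H|^2-C|H||\nabla\Psi(U)|-C(1+|H|)$. The chain rule and Young's inequality give \eqref{sub}. For $G$ take a multiple of $e^{\lambda|U|^2}$. For the last statement take $\Psi=|U|^2$, multiply \eqref{sub} by the square of a cutoff function $\eta$ and use \eqref{parts}. The integral of $\eta^2\LL E$ is at most $C\lambda\int E|\nabla\Psi(U)|\big(\eta|\nabla\eta|+\eta^2(1+|H|)\big)$, which can be absorbed if $\lambda$ is large.
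\end{proof}

\subsection{A modulus of continuity for the complex tangent space}

\begin{theorem}\label{modulus}
For every $\s>0$ there is $\rho>0$, depending only on $\s$, $n$ and $L$, such that the oscillation of $A$ on $B_\rho(x_0)$ is at most $\s$.
\end{theorem}

\begin{proof}
We find a scale at which $M$ is close to a complex hyperplane, and then show that $A$ is close to the slope of that hyperplane.

\smallskip\noindent{\it Step 1.} Given $\e>0$, we claim that there are $r\in[c_\e,\e]$ and $x_1\in B_{\e r}(x_0)$ such that, in the frame $(h,r,r)$ at $x_1$ with $h(z)=w(x_1)+A(x_1)\cdot(z-z_1)$,
\begin{equation}\label{cone}
|\Im\omega|\le L|\Re\omega|+C\e\qquad\text{on }M,\text{ for }|\zeta|\le1,\ |\tau|\le1 .
\end{equation}
Let $\kappa\ll\e$ and let $S(R)$ be the maximum of $G$ on $\overline{B_R(x_0)}$. Since $S$ is monotone and bounded, there is $R=\kappa^j$, with $1\le j\le C/\kappa$, such that $S(R)-S(\kappa R)\le\kappa$. Choose $x_1\in\overline{B_{\kappa R}(x_0)}$ with $G(x_1)=S(\kappa R)$. If $C$ is large, the function $f=|U-U(x_1)|^2+C(S(R)-G)$ satisfies on $B_R(x_0)$
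\[
f\ge c|A-A(x_1)|^2,\qquad \LL f\le C,\qquad f(x_1)\le C\kappa .
\]
Take $r=cR$, so that $\{|\zeta|\le3,\ |\tau|\le1\}\subset B_R(x_0)$. By \eqref{hol}, $r^2\LL|\omega|^2\le C(f+r)$ on this set.

Let $|\zeta_*|\le1$. As $\wt u$ is Lipschitz, \eqref{cone} follows if we find a point of $M$ with $|\zeta-\zeta_*|\le\e$ and $|\omega|\le\e$. Suppose there is none. Then $x_1$ lies in $\mathcal R=\{\e<|\zeta-\zeta_*|<2,\ |\tau|<1\}$. Let
\[
\beta=\e^2\big(e^{-\lambda|\zeta-\zeta_*|^2}-e^{-4\lambda}\big),
\]
with $\lambda=\lambda_\e$ so large that $r^2\LL\beta\ge c_\e$ in $\mathcal R$. For $\Lambda>0$ the function $\Xi=|\omega|^2+\Lambda f-\beta$ is nonnegative on $\p\mathcal R$. At a negative minimum we would have $\Lambda f\le1$, and so
\[
0\le r^2\LL\Xi\le C/\Lambda+Cr+C\Lambda r^2-c_\e .
\]
This is impossible if $\Lambda$ is large and then $\kappa$ is small. Hence $\Xi(x_1)\ge0$, which gives $C\Lambda\kappa\ge\beta(x_1)\ge c_\e$. This is false for small $\kappa$.

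\smallskip\noindent{\it Step 2.} Apply Lemma \ref{convex} to
\[
\Psi(U)=|2iu_z-(1-iu_t)A(x_1)|^2+\s|U|^2=(1+u_t^2)|A-A(x_1)|^2+\s|U|^2 .
\]
We get $E\le C_\s$ and $\LL E\ge-C_\s$. Moreover $\Psi\le C_1\s$ wherever $|A-A(x_1)|^2\le\s$.

Let $C$ be the constant in \eqref{cone} and put $\xi=2C\e+i\omega$. By \eqref{cone}, $|\arg\xi|\le\pi-c$ and $|\xi|\ge c(\e+|\omega|)$. So, for a small $c_0$, the function $\Phi=\Re\sqrt\xi-c_0|\omega|^2$ satisfies $\Phi\ge c_0|\omega|^2$. By \eqref{hol} and $r\le\e$,
\[
r^2\LL\Phi\le-c|A-A(x_1)|^2+C\sqrt\e .
\]
Consider $\Xi=E-e^{\lambda C_1\s}-\Lambda\Phi-C_\s|\zeta|^2$ on $\overline\CC$. If $\Lambda$ is large, depending on $\s$, then $\Xi\le0$ on $\p\CC$. At a positive maximum we would have $|A-A(x_1)|^2>\s$, and so
\[
0\ge r^2\LL\Xi\ge c\Lambda\s-C_\s-C\Lambda\sqrt\e .
\]
This is impossible if $\Lambda$ is large and $\e$ is small. Hence $\Xi\le0$. On $B_{\e r}(x_0)$ we have $|\zeta|+|\omega|\le C\e$, so that $E\le e^{\lambda C_1\s}+C_\s\sqrt\e$. For small $\e$ this gives $|A-A(x_1)|^2\le2C_1\s$ on that ball. Since $\s$ is arbitrary, the proof is complete.
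\end{proof}

\subsection{Consequences for limit solutions}

\begin{corollary}\label{limit}
Let $u$ be a limit solution with approximating sequence $(u_\nu)$.
\begin{enumerate}
\item $A$ is continuous, $A\in W^{1,2}_\loc$, and $A_\nu\to A$ locally uniformly.
\item For each $x_0$, with $h(z)=w(x_0)+A(x_0)\cdot(z-z_0)$, we have $u(z,\Re h)-\Im h=o(|z-z_0|)$. If a smooth $\phi$ touches $u$ at $x_0$, then $A[\phi](x_0)=A(x_0)$.
\item On a leaf $w=h(z)$ we have $\p h=A$. If $\psi(z)$ is $C^1$ and $d\psi=\alpha(z,\psi(z))$, then the part of $M$ where $t=\psi(z)$ is a leaf.
\end{enumerate}
\end{corollary}

\begin{proof}
The $A_\nu$ are equicontinuous by Theorem \ref{modulus} and bounded in $W^{1,2}_\loc$ by Lemma \ref{convex}. Their limit is identified by passing to the weak limit in $(1-i\p_tu_\nu)A_\nu=2i\p_zu_\nu$. This proves (1). In the coordinates $(z,w-h(z))$ we have $|\wt u_z|\le C|A-A(x_0)|$, which gives the first statement of (2). If $\phi$ touches $u$, the differential of $\phi(z,\Re h)-\Im h$ at $z_0$ must then vanish, and this is the second statement. For a leaf through $x_0$, (2) shows that the linear function $(\p h(z_0)-A(x_0))\cdot z$ takes values in $\{|\Im|\le L|\Re|\}$. So it is zero. For $\psi$ as in (3), (2) shows that $w$ is a complex differentiable function of $z$ on $\{t=\psi(z)\}$.
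\end{proof}

\section{Ball-box theorem near a rigid graph}\label{ballbox}

The graph of a function $u_0(z)+c_*t$ is called \emph{rigid}. The main result of this section is the following theorem, proved in Subsection \ref{higher}. Norms of the data are taken on a fixed neighborhood of the values of $(z,A)$ and $(z,w)$ on the rigid graph.

\begin{theorem}\label{small}
Let $g_0$ be a constant positive matrix. Let $u_*=u_0(z)+c_*t$ be smooth on a closed ball $B$ centered at the origin, and assume that $\p\bar\p u_0$ does not vanish to infinite order at $0$. Put $K_0(z)=g_0^{j\bar k}\ell_{j\bar k}[u_*]$. There are $\e_0>0$, an integer $N$ and a smaller concentric ball $B'$ with the following property. If $u$ is a limit solution in $B$ and
\[
\|u_\nu-u_*\|_{C^1(B)}+\|g-g_0\|_{C^2}+\|K-K_0\|_{C^{N+1}}\le\e_0\qquad\text{for all large }\nu,
\]
then $u_\nu\to u$ in $C^\infty(B')$, and the Levi form of $u$ vanishes on no open subset of $B'$.
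\end{theorem}

\subsection{A class of graphs which is stable under scaling}
Fix $N\ge2$ and $g_0$, and put $\Delta_0=2g_0^{j\bar k}\p_{z_j}\p_{\bar z_k}$. In this section the constants depend on $n$, $N$ and $g_0$. Call a real polynomial \emph{reduced} if it contains no monomial $z^\beta$ or $\bar z^\beta$, $|\beta|\ge0$. Every real polynomial has the form $\Im h+\Pi$, with $h$ holomorphic and $\Pi$ reduced. Let $\mathcal P$ be the set of reduced polynomials of degree at most $N$ with $\max_{|z|\le1}|\p\Pi|=1/32$. By compactness, for $\Pi\in\mathcal P$ the jet of order $N-2$ of $\p\bar\p\Pi$ has norm at least $c$ at every point of the unit ball.

Let $\GG(\e,\s)$ be the class of smooth solutions of \eqref{eq} in $\CC=\{|z|<1,|t|<1\}$ such that $u(0)=0$ and, for some $\Pi\in\mathcal P$,
\begin{gather}
|A-2i\p\Pi|\le\e,\qquad \|K(\cdot,0)-\Delta_0\Pi\|_{C^N}\le\e,\label{G1}\\
|u_t|\le\s,\qquad \|g-g_0\|_{C^2}\le\s,\qquad \|K_w\|_{C^N}\le\s .\label{G2}
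\end{gather}
The norms are taken for $|z|<1$, $|w|<2$, $|A|<1$. We always have $\e,\s\le1/32$.

Take a sequence of solutions in $\GG(\e,\s)$ with $\s\to0$. Along a subsequence, $\Pi$ converges and $u$ converges to a function $u_0(z)$. By Theorem \ref{modulus}, $A\to2i\p u_0$ locally uniformly. The functions $K(\cdot,0)$ converge in $C^{N-1}$, and their limit is $\Delta_0u_0$ by the stability of viscosity solutions. Schauder estimates give $\|u_0-\Pi\|_{C^{N+1}}\le C\e$ for $|z|\le7/8$. Testing \eqref{drift} for $u_t$ with $\eta^2u_t$, and using \eqref{parts} and Lemma \ref{convex}, we get $\int\eta^2|\nabla u_t|^2\le C_\eta\s$. So $TA\to0$ in $L^2_\loc$, by \eqref{Adot}.

In particular, given $\e'>0$, if $\s$ is small then each $u\in\GG(\e,\s)$ has a \emph{model} $u_0(z)$ such that, on $\frac78\CC$,
\begin{equation}\label{model}
\|u_0-\Pi\|_{C^{N+1}}\le C\e,\qquad |A-2i\p u_0|\le\e',\qquad \|K(\cdot,0)-\Delta_0u_0\|_{C^{N-1}}\le\e'.
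\end{equation}

\begin{lemma}\label{repro}
There are $\theta,\e>0$ such that, for all small $\s$, the following holds. If $u\in\GG(\e,\s)$ and $x_1\in\frac12\CC$, there is a frame $(h,\theta,\delta)$ centered at $x_1$, with $c\theta^N\le\delta\le C\theta^2$, whose box lies in $B_{1/4}(x_1)$ and in which $\wt u\in\GG(\e,\s)$.
\end{lemma}

\begin{proof}
Write the Taylor polynomial of degree $N$ of the model $u_0$ at $z_1$ as $\Im h(z)+\Pi_1(z-z_1)$, with $\Pi_1$ reduced, and change the constant term of $h$ so that $h(z_1)=w(x_1)$. The coefficients of $h$ are bounded. If $\e$ is small, \eqref{model} gives $c\le\|\Pi_1\|\le C$. Choose $\delta$ so that $\wt\Pi(\zeta)=\delta^{-1}\Pi_1(\theta\zeta)$ is in $\mathcal P$. Then $c\theta^N\le\delta\le C\theta^2$, and the box has diameter at most $C\theta$.

The derivatives of $u_0$ of order $N+1$ are bounded by $C\e$. Hence
\[
|\wt A-2i\p\wt\Pi|\le\frac\theta\delta\,(C\e\theta^N+\e')\le C\e\theta+C\theta^{-N}\e'.
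\]
Replacing $K(z,h(z))$ by $K(z,0)$ costs at most $C\s$ in $C^N$. The polynomial $\Delta_0\Pi_1$ is the Taylor polynomial of degree $N-2$ of $\Delta_0u_0$. So, for $|z-z_1|<\theta$, the derivatives of order $k$ of $K(z,0)-\Delta_0\Pi_1(z-z_1)$ are bounded by $C\e\theta^{N-1-k}+\e'$ if $k\le N-2$, and by $\e$ if $k=N-1,N$. Multiplying by $\theta^{2+k}/\delta$ we find
\[
\|\wt K(\cdot,0)-\Delta_0\wt\Pi\|_{C^N}\le C\e\theta+C\theta^{-N}(\e'+\s).
\]
Thus \eqref{G1} holds for $\wt u$ if we choose first $\theta$, then $\e'$ and then $\s$. As for \eqref{G2}, the slope is unchanged, and by \eqref{scaled} the derivatives of $\wt g$ are bounded by $C\theta\s$, while $\|\wt K_\omega\|_{C^N}\le C\theta^2\s$.
\end{proof}

From now on $\theta$ and $\e$ are fixed and $\s$ is small. Iterating the lemma, we get for each $x\in\frac12\CC$ and $j\ge1$ a frame of radius $\theta^j$ centered at $x$, in which $\wt u\in\GG(\e,\s)$. Let $Q_j(x)$ be its box. Then $Q_{j+1}(x)\subset\frac12Q_j(x)$ and $|Q_{j+1}(x)|\ge c|Q_j(x)|$.

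\subsection{Ball-box theorem}
Let $d$ be the control distance of $X_1,\dots,X_{2n}$ in $\CC$, and let $B(x,r)$ be its balls.

\begin{theorem}\label{bb}
There are $C$ and $N'$ such that, if $\s$ is small and $u\in\GG(\e,\s)$, then for $x\in\frac12\CC$ and $j\ge2$
\[
B(x,C^{-1}\theta^j)\subset\tfrac12Q_j(x)\subset Q_j(x)\subset B(x,C\theta^j).
\]
Consequently $|B(x,2r)|\le C|B(x,r)|$ for $r\le C^{-1}$, and $d(x,y)\le C|x-y|^{1/N'}$ for $|x-y|\le C^{-1}$.
\end{theorem}

\begin{proof}
The first inclusion holds because $|\wt A|\le1/8$ in every frame. For the last one, since $Q_j(x)\subset\frac12Q_{j-1}(x)$, it suffices to prove that $d(x,y)\le C$ for all $x,y\in\frac12\CC$ and all $u\in\GG(\e,\s)$.

Let $\alpha_0=\Re(2i\p u_0\cdot dz)$ be the form of the model. By \eqref{model}, the ball $|z|<1/2$ contains a complex disc of radius $c$ on which $|d\alpha_0|\ge c$. Going around circles in this disc a bounded number of times, in either direction, we can give $\oint\alpha_0$ any value in $[-2,2]$. Since $|\alpha_0|\le1/8$, there is a path from $x$ to $y$ in $\frac34\CC$, of length at most $C$, on which $dt=\alpha_0$.

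Lift the same path in $z$, starting from $x$, by $dt=\alpha$. As $\alpha_0$ does not depend on $t$, the lift ends at a point $y'$ which differs from $y$ only in $t$, and by at most $C\e'$. If $\s$ is small, $y'\in\frac12Q_1(y)$. Repeat the construction in $Q_1(y)$ with the points $y'$ and $y$, and so on. The path of the $j$-th step has length at most $C\theta^j$, and the endpoints converge to $y$. So $d(x,y)\le C$.

The doubling property follows. The last estimate holds because $Q_j(x)$ contains a Euclidean ball centered at $x$ of radius $c(c\theta^N)^j$.
\end{proof}

\subsection{A subelliptic estimate}

\begin{proposition}\label{subell}
There are $s_0>0$ and $C$ such that, if $\s$ is small and $u\in\GG(\e,\s)$, then
\begin{equation}\label{Hs}
\|f\|_{H^{s_0}}\le C\big(\|\nabla f\|_{L^2}+\|f\|_{L^2}\big)\qquad\text{for all }f\in C_0^\infty(\tfrac14\CC).
\end{equation}
\end{proposition}

\begin{proof}
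Let $O(x,r)$ be the root mean square of $f-f_{B(x,r)}$ on $B(x,r)$, and let $P(x,r)$ be that of $|\nabla f|$. Let $f_r(x)$ be the average of $f$ with respect to the weight $(r-d(x,\cdot))_+$.

\smallskip\noindent{\it Step 1.} There is $\lambda>1$ such that for every $\kappa>0$, if $\s$ is small enough,
\begin{equation}\label{onestep}
|f_{r'}(y)-f_r(x)|\le\kappa\,O(x,\lambda r)+C_\kappa\,r\,P(x,\lambda r)
\end{equation}
whenever $x\in\frac12\CC$, $r$ is small, $d(x,y)\le r$ and $r/2\le r'\le r$.

By Theorem \ref{bb} there is $j$ with $\theta^j$ comparable to $r$ and $B(x,2r)\subset\frac12Q_j(x)\subset Q_j(x)\subset B(x,\lambda r)$. In the frame of $Q_j(x)$ it suffices to bound the left-hand side by $\kappa\|f-f_\CC\|_{L^2(\CC)}+C_\kappa\|\nabla f\|_{L^2(\CC)}$. If this fails, there is a sequence of solutions with $\s\to0$ and of functions $f$, bounded in $L^2(\CC)$, such that $\nabla f\to0$ in $L^2$ and the left-hand side equals $1$. Along a subsequence $\alpha\to\alpha_0$ locally uniformly and $T\alpha\to0$ in $L^2_\loc$. So we can pass to the limit in
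\[
\int f\,(X_a\psi+\psi\,T\alpha_a)=-\int\psi\,X_af ,\qquad\psi\in C_0^\infty(\CC),
\]
and the weak limit of $f$ solves the system of Lemma \ref{loops}. By the first estimate in \eqref{model}, $d\alpha_0$ vanishes on no open subset of $|z|<7/8$. So the weak limit is constant in $\frac78\CC$. The normalized weights are bounded and equicontinuous, by Theorem \ref{bb}. Hence both averages converge to that constant, which is a contradiction.

\smallskip\noindent{\it Step 2.} Let $O(r)$ be the $L^2$ norm of $O(\cdot,r)$, for $r\le r_0$ with $r_0$ small. For $y\in B(x,r)$ write
\[
f(y)-f_r(x)=f_r(y)-f_r(x)+\sum_{k\ge0}\big(f_{2^{-k-1}r}(y)-f_{2^{-k}r}(y)\big)
\]
and apply \eqref{onestep} to each difference. By the doubling property, averaging over balls of a given radius is bounded on $L^1$. Therefore, for $\lambda r\le r_0$,
\[
O(r)\le C\sum_{k\ge0}\Big(\kappa\,O(2^{-k}\lambda r)+C_\kappa2^{-k}r\|\nabla f\|_{L^2}\Big).
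\]
The number $\Theta=\sup_{r\le r_0}O(r)/r$ is finite because $f$ is smooth. We obtain $\Theta\le C\kappa\lambda\Theta+C_\kappa\|\nabla f\|_{L^2}+C\|f\|_{L^2}$. Fix $\kappa$ so that the first term can be absorbed.

The same sum now gives $\|f-f_r\|_{L^2}\le Cr(\|\nabla f\|_{L^2}+\|f\|_{L^2})$. If $|y|\le cr^{N'}$, then $d(x,x+y)\le r$, and \eqref{onestep} gives the same bound for $f_r(\cdot+y)-f_r$. Hence
\[
\|f(\cdot+y)-f\|_{L^2}\le C|y|^{1/N'}\big(\|\nabla f\|_{L^2}+\|f\|_{L^2}\big).
\]
This implies \eqref{Hs} for any $s_0<1/N'$.
\end{proof}

\subsection{Higher derivatives}\label{higher}

\begin{proposition}\label{all}
If $\s$ is small and $u\in\GG(\e,\s)$, then all derivatives of $u$ are bounded on compact subsets of $\frac14\CC$, in terms of bounds for the derivatives of $g$ and $K$.
\end{proposition}

\begin{proof}
Assume that the derivatives of order at most $p\ge1$ are bounded. We bound $D^{p+1}u$ on a small ball. Let $\kappa>0$ be a small number, to be fixed below in terms of $n$, $N$ and $g_0$. Constants denoted by $C_1$ or $C_2$ may depend on everything.

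\smallskip\noindent{\it Step 1. Structure of the equations.} For a coordinate derivative $\p$ and any function $Y$,
\begin{equation}\label{comm}
[\p,\LL]Y=(\p\gamma^{ab})X_aX_bY+\gamma^{ab}(\p\alpha_a)TX_bY+\gamma^{ab}X_a\big((\p\alpha_b)TY\big).
\end{equation}
Here $|D\alpha|\le C|H|$, $|D\gamma|\le C(1+|H|)$, and $|D\nabla Y|\le C(|\nabla DY|+|H||DY|)$. By \eqref{diff}, $\LL U$ is a polynomial of degree two in $\nabla U$, whose coefficients are smooth functions of $(x,u,U)$. By \eqref{comm} and induction, for $p\ge2$, $\LL D^pu$ is an affine function of $\nabla D^pu$, whose coefficients are smooth functions of $(x,u,\dots,D^pu)$.

If $p\ge2$, let $Y$ be $D^pu$ divided by its bound. If $p=1$, use $|u_t|\le\s$ and Theorem \ref{modulus} to choose the ball so small that the oscillation of $U$ is at most $C\s$, and let $Y=(U-U(x_1))/(C\s)$, where $x_1$ is the center. In both cases $|Y|\le1$. Put
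\[
V=(1+|DY|^2)^{1/2},\qquad \mu=\kappa|\nabla Y|+C_1 .
\]
Differentiate the equation for $Y$ once, and write the last term of \eqref{comm} in divergence form. If $\s\le c\kappa$, in both cases we get $1+|H|\le\mu$ and
\begin{equation}\label{structure}
\begin{gathered}
|\LL Y|\le\mu(1+|\nabla Y|),\qquad \LL DY=X_af_a+f_0,\\
|f_a|\le\mu V,\qquad |f_0|\le\mu|\nabla DY|+\mu(1+|\nabla Y|)V .
\end{gathered}
\end{equation}
Indeed, for $p=1$ we have $H=C\s\nabla Y$, so that the terms of highest growth carry a factor $\s$. For $p\ge2$, $H$ is bounded and the term $\kappa|\nabla Y|$ in $\mu$ is not needed.

\smallskip\noindent{\it Step 2. Energy estimates.} For $q\ge2$ and a cutoff function $\eta$, put
\[
I=\int\eta^2V^{q-2}|\nabla DY|^2,\qquad J=\int\eta^2V^q|\nabla Y|^2,\qquad R=\int(\eta^2+|D\eta|^2)V^q .
\]
Test the second equation in \eqref{structure} with $\eta^2V^{q-2}DY$ and the first with $\eta^2V^qY$. By \eqref{parts} and Young's inequality,
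\begin{equation}\label{cacc}
I\le Cq^2\kappa J+C_2q^2R,\qquad J\le Cq^2I+C_2R .
\end{equation}
Let $\chi>1$ be such that $H^{s_0}\subset L^{2\chi}$, and fix $q_0>2\chi/(\chi-1)$. Choose $\kappa$ so that $C^2q_0^4\kappa\le1/2$. Then
\begin{equation}\label{IR}
I\le C_2R\qquad\text{for }2\le q\le q_0 .
\end{equation}

\smallskip\noindent{\it Step 3. Iteration.} By \eqref{IR} with $q=2$ and by \eqref{Hs}, $\|\eta DY\|_{H^{s_0}}\le C_2R^{1/2}$. Since $|Y|\le1$, we also have $\|\eta DY\|_{H^{-1}}\le C\|\eta\|_{C^1}$. Interpolation gives, on concentric balls of radii $\rho<\rho'$,
\[
\|V\|_{L^2(B_\rho)}\le\tfrac12\|V\|_{L^2(B_{\rho'})}+C_2(\rho'-\rho)^{-C}.
\]
Iterating over radii we bound $V$ in $L^2_\loc$. Next, \eqref{IR} and \eqref{Hs}, applied to $\eta V^{q/2}$, raise the exponent from $q$ to $\chi q$. After finitely many steps $V$ is bounded in $L^{q_0}_\loc$. Finally, since $|\nabla Y|\le CV$, the first inequality in \eqref{cacc} gives for every $q\ge2$
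\[
\int\eta^2|\nabla V^{q/2}|^2\le C_2q^4\int(\eta^2V^2+|D\eta|^2)V^q .
\]
The potential $V^2$ lies in $L^{q_0/2}$, and $q_0/2>\chi/(\chi-1)$. So Moser's iteration, with the Sobolev inequality given by \eqref{Hs}, bounds $V$ in $L^\infty_\loc$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
A rotation of the $w$ plane preserves the form of \eqref{eq} and reduces us to $c_*=0$. Choose $N$ so that the reduced part of the Taylor polynomial of degree $N$ of $u_0$ at $0$ is not zero. Build a frame $(h,r,\delta)$ for $u_\nu$ at the origin from this polynomial, as in Lemma \ref{repro}. Then $\delta\ge cr^N$, with $c$ depending on $u_0$, while the Taylor remainder is $O(r^{N+1})$. If we choose $r$ small and then $\e_0$ small, the estimates in that lemma show that $\wt u_\nu\in\GG(\e,\s)$ for large $\nu$. Proposition \ref{all} gives convergence in $C^\infty$ near the origin. Estimate \eqref{Hs} passes to the limit. It could not hold if the $X_a$ commuted on an open set, so the Levi form vanishes on no open set.
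\end{proof}

\section{Regularity theorems}\label{reg}

\subsection{Blow-up}\label{blowup}
Let $u$ be a limit solution with approximating sequence $(u_\nu)$. Fix $x_0$ and $m\ge2$. A frame $(h,r,\delta)$ centered at $x_0$ is \emph{admissible} if $h$ is a polynomial of degree at most $m$, $\delta\le r$, and $|\wt A|\le1$ in $\CC$. Let $\delta(r)$ be the infimum of the admissible $\delta$. Taking $h$ affine and using the continuity of $A$, we see that $\delta(r)=o(r)$. In an admissible frame $|\wt u_\zeta|\le C$, and so
\begin{equation}\label{close}
|u(z,\Re h)-\Im h|\le C\delta\qquad\text{for }|z-z_0|\le r .
\end{equation}
Assume that
\begin{equation}\label{lower}
\delta(r)\ge cr^m\qquad\text{for all small }r .
\end{equation}
By \eqref{close}, this holds if $x_0$ is of type at most $m$. Then $\delta(r)r^{-m-1/2}\to\infty$. Choosing radii which almost minimize this quantity on the intervals $(0,1/k]$, we find admissible frames $(h_k,r_k,\delta_k)$ with $r_k\to0$, $\delta_k\le2\delta(r_k)$ and
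\begin{equation}\label{doubling}
\delta(\vartheta r_k)\ge\tfrac14\vartheta^{m+1/2}\delta_k\qquad\text{for all }0<\vartheta\le1 .
\end{equation}
Write $\wt u_k$ and $\wt u_{k,\nu}$ for $u$ and $u_\nu$ in the $k$-th frame.

\begin{lemma}\label{blow}
Along a subsequence, $\wt u_k\to\wt u$ uniformly in $\CC$, and the data \eqref{scaled} converge in $C^\infty_\loc$ to a constant matrix $g_0$ and a polynomial $P(\zeta)$. If $\nu(k)$ grows fast enough, $\wt u_{k,\nu(k)}$ is an approximating sequence for $\wt u$. Moreover, $\wt u$ is not foliated near the origin.
\end{lemma}

\begin{proof}
The $\wt u_k$ are uniformly Lipschitz. We have $\delta_k/r_k\to0$, and $\p h_k\to A(x_0)$ uniformly for $|z-z_0|\le r_k$. Since the degree of $h_k$ is bounded, $\wt g_k\to g(z_0,A(x_0))$ in $C^\infty_\loc$. The $\omega$-derivative of $\wt K_k$ carries a factor $r_k^2$. Replacing $K$ by its Taylor polynomial of degree $m$ changes $\wt K_k$ by $O(r_k^{m+3}/\delta_k)=o(1)$. So $\wt K_k=P_k(\zeta)+o(1)$ in $C^\infty_\loc$, where $P_k$ is a polynomial of degree at most $m^2$. By \eqref{close} and Lemma \ref{contact}, $\inf|P_k|\le C\rho^{-2}+o(1)$ on every ball of radius $\rho$ contained in $|\zeta|<1$. Hence the $P_k$ are bounded, since otherwise a subsequence of $P_k/\|P_k\|$ would converge to a nonzero polynomial with dense zeros. For fixed $k$, Corollary \ref{limit} shows that $|\wt A_{k,\nu}|\le2$ for large $\nu$. This proves the first two statements. It also follows that $\wt A_k\to\wt A$ locally uniformly.

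Suppose that $\wt u$ is foliated near the origin, and let $h_y$ be the leaf through $y=(\zeta,\tau)$. The function $h_y-h_0$ takes values in $\{|\Im|\le L|\Re|\}$. By the open mapping theorem it is identically zero or it never vanishes. So its real part has constant sign. The gradient estimate for positive harmonic functions and Corollary \ref{limit} give, for $y$ near $0$,
\[
|\wt A(y)-\p h_0(\zeta)|=|\p(h_y-h_0)(\zeta)|\le C|\tau-\Re h_0(\zeta)| .
\]
Let $h_*$ be the Taylor polynomial of degree $m$ of $h_0$. Where $|\zeta|\le\vartheta$ and $|\tau-\Re h_*|\le\Lambda\vartheta^{m+1}$, we get
\[
|\wt A-\p h_*|\le C\Lambda\vartheta^{m+1}+C\vartheta^m\le\tfrac12\Lambda\vartheta^m
\]
if $\Lambda$ is large and $\vartheta$ is small. Thus, for large $k$, the polynomial $h_k(z)+\delta_kh_*((z-z_0)/r_k)$ gives $\delta(\vartheta r_k)\le\Lambda\vartheta^{m+1}\delta_k$. For small $\vartheta$ this contradicts \eqref{doubling}.
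\end{proof}

\subsection{Existence of regular points}
We first show that, near a rigid graph with nonzero Levi form, the complex tangent space controls the slope.

\begin{lemma}\label{slope}
Let $u=u_0(z)+c_*t$ be a smooth limit solution whose Levi form vanishes nowhere. Then every approximating sequence converges in $C^1_\loc$.
\end{lemma}

\begin{proof}
Fix $x_1$ and a small closed ball $B$ centered at $x_1$. Let $a=A_\nu-A$ and let $\e\ge\sup_B|a|$ be positive, with $\e\to0$. We use the operators of $u_\nu$. Since $A$ does not depend on $t$, \eqref{levi} gives $\bar Za=i(e^{iv_\nu}\ell_\nu-e^{iv}\ell)$. The anti-Hermitian part of $-ie^{-iv_\nu}\bar Za$ is therefore $i\sin(v_\nu-v)\ell$. Hence
\[
|\nabla a|\ge c|v_\nu-v| .
\]
By \eqref{drift}, $|\LL a|\le C(1+|H|^2)$. With $G$ as in Lemma \ref{convex}, the function $Y=|a|^2+C\e G$ satisfies $0\le Y\le C\e$ and $\LL Y\ge c|v_\nu-v|^2-C\e$. By the same lemma, $E=\exp(\lambda|Du_\nu-Du(x_1)|^2)$ satisfies $\LL E\ge-C$.

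If $\Lambda$ is large, $\Xi=E+\e^{-1/2}Y-\Lambda|x-x_1|^2$ takes its maximum over $B$ at an interior point. There $\LL\Xi\le0$, which gives $|v_\nu-v|^2\le C_\Lambda\sqrt\e$. Since the gradient is a smooth function of $(A,v)$, at that point $E\le1+C|x-x_1|^2+C_\Lambda\sqrt\e$, with $C$ independent of $\Lambda$. Taking $\Lambda\ge C$ we get $E(x_1)\le\max\Xi\le1+C_\Lambda\sqrt\e$. The estimate is locally uniform in $x_1$.
\end{proof}

\begin{proposition}\label{point}
Let $u$ be a limit solution which is not flat in an open set, and let $(u_\nu)$ be an approximating sequence. Then there is a nonempty open subset on which $u_\nu\to u$ in $C^\infty$ and $\ell\ne0$.
\end{proposition}

\begin{proof}
We may assume that a smooth $\phi$ touches $u$ from above at a point $x_1$ where $\ell[\phi]$ has a negative eigenvalue; the other case is symmetric. Call such points \emph{contact points}. We work in a small product neighborhood of $x_1$.

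\smallskip\noindent{\it Step 1. The contact points project onto a set of positive measure in $\C^n$.} Adding a small quadratic to $\phi$, we may assume $u-\phi\le-c|x-x_1|^2$. Let $\Phi(z)=\max_t(u-\phi)(z,t)$. For $z$ near $z_1$ the maximum is attained near $t_1$. If $\psi(z)$ touches $\Phi$ from above, then $\phi+\psi$ touches $u$ from above. So $\tr(g\,\p\bar\p\psi)\ge-C$ for some uniformly positive matrix $g$, that is, $\Phi$ is a viscosity subsolution of a Pucci inequality with bounded right-hand side. The function $\Phi+c\rho^2$ is nonpositive on $|z-z_1|=\rho$, and its maximum $c\rho^2$ is attained at $z_1$. By the Aleksandrov--Bakelman--Pucci estimate \cite[Theorem 3.2]{CC}, on a set of positive measure it is nonnegative and is touched from above by affine functions of slope $O(\rho)$. Adding these affine functions to $\phi$ we get contact points, if $\rho$ is small.

By Corollary \ref{limit}, $TA\in L^2$. So we can choose a contact point $x_0$ such that $z_0$ is a Lebesgue point, with finite value, of $z\mapsto\int_I|TA|^2dt$ for every interval $I$ with rational endpoints. Then, for every $\Lambda$,
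\begin{equation}\label{good}
r^{-2n}\int_{|z-z_0|<r}\int_{|t-t_0|<\Lambda r}|TA|^2\longrightarrow0\qquad\text{as }r\to0 .
\end{equation}

\smallskip\noindent{\it Step 2. At $x_0$, \eqref{lower} holds with $m=2$.} Let $\phi$ be a test function at $x_0$ and let $e$ be a unit vector with $\ell[\phi](e,\bar e)<0$. Let $(h,r,\delta)$ be admissible with $\delta\le r^2$. By \eqref{close}, $F(z)=\phi(z,\Re h)-\Im h\ge-C\delta$, and $F(z_0)=0$. By Corollary \ref{limit}, $h(z)=w(x_0)+A[\phi](x_0)\cdot(z-z_0)+o(r)$. Expand $\phi$ to second order at $x_0$. The first order terms give a pluriharmonic function of $z$. So the mean of $F$ on the circle $z_0+re^{i\vartheta}e$ is
\[
r^2\,\frac{\ell[\phi](e,\bar e)}{2\cos v[\phi]}+o(r^2)\le-cr^2 .
\]
Hence $\delta\ge cr^2$.

\smallskip\noindent{\it Step 3. The blow-up at $x_0$ has a rigid piece.} Let $\wt u$ be given by Lemma \ref{blow}. The integral of $|\p_\tau\wt A_k|^2$ over $\CC$ is $r_k^2/\delta_k$ times $r_k^{-2n}\int|TA|^2$, the last integral being taken over the $k$-th box. It tends to zero by Step 2 and \eqref{good}. So $\wt A$ does not depend on $\tau$. The form $\wt\alpha$ is not closed, since otherwise $\wt u$ would be foliated near the origin, by Corollary \ref{limit}(3).

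Differentiating $\wt Z\wt u=\wt A/2i$ in $\tau$, we see that $\wt u_\tau$ solves the system of Lemma \ref{loops}. Hence $\wt u=u_0(\zeta)+c_*\tau$ near a point over the support of $d\wt\alpha$. The function $u_0$ solves a Poisson equation with constant coefficients and polynomial right-hand side, so it is analytic. It is not pluriharmonic, because $d\wt\alpha\ne0$. Thus there is a closed ball $B$ near which $\wt u$ is rigid with nonzero Levi form.

By Lemma \ref{slope}, every approximating sequence $\wt u_{k,\nu(k)}$ converges in $C^1(B)$. So, if $k$ is large and fixed, the functions $\wt u_{k,\nu}$ satisfy the assumption of Theorem \ref{small} for all large $\nu$. That theorem concludes the proof.
\end{proof}

\begin{theorem}\label{generic}
Let $K$ be smooth and let $u$ be a Lipschitz viscosity solution of the Levi mean curvature equation, in any dimension. Then $A$ is continuous. Moreover, there is an open dense set near each point of which $u$ is either smooth with nonzero Levi form, or foliated.
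\end{theorem}

\begin{proof}
Continuity follows from Proposition \ref{regular} and Corollary \ref{limit}. If $u$ is flat in an open set, apply Theorem \ref{chirka}. If it is not, neither is $\wh u$, and we apply Proposition \ref{point}.
\end{proof}

\subsection{Propagation of minima}

\begin{proposition}\label{propagation}
Let $u$ be a limit solution in a connected open set $\Omega$, and assume that $M$ contains no leaf. Let $(u_\nu)$ be an approximating sequence, and let $f_\nu\ge0$ be smooth with $\LL_\nu f_\nu\le\e_\nu\to0$. Then the closed set
\[
\NN=\Big\{x\in\Omega:\ \liminf_{\nu\to\infty,\ y\to x}f_\nu(y)=0\Big\}
\]
is either empty or equal to $\Omega$.
\end{proposition}

\begin{proof}
\noindent{\it Step 1. If $\psi$ is smooth and $\psi|_\NN$ has a local maximum at $x\in\NN$, then $\nabla\psi(x)=0$.} Otherwise let $\phi(y)=e^{\lambda(\psi(y)-\psi(x))}-1-|y-x|^4$. By \eqref{Lf} and the uniform convergence of $A_\nu$, for large $\lambda$ we have $\LL_\nu\phi\ge1$ on a small ball $B=B_\rho(x)$ and for large $\nu$. The compact set $\p B\cap\{\phi\ge-\rho^4/2\}$ does not meet $\NN$. So there is $\kappa>0$ such that $f_\nu\ge\kappa(\phi+\rho^4/2)$ on $\p B$ for large $\nu$. By the maximum principle the same holds in $B$. This contradicts $x\in\NN$.

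\smallskip\noindent{\it Step 2.} Suppose that $\NN$ is neither empty nor $\Omega$. Take an open ball in $\Omega\setminus\NN$ with a boundary point $x_1\in\NN$. By Step 1 its normal at $x_1$ is orthogonal to all the $X_a$, so it has a nonzero $t$-component. Say that $(z_1,t)\notin\NN$ for $t_1<t\le t_1+\rho$. For $z$ near $z_1$ we have $(z,t_1+\rho)\notin\NN$, and we put
\[
\Phi(z)=\max\Big(\{t_1-\rho\}\cup\{t\le t_1+\rho:\ (z,t)\in\NN\}\Big).
\]
This function is upper semicontinuous and $\Phi(z_1)=t_1$. Let a smooth $\psi$ touch $\Phi$ from above at $z$. If $\Phi(z)=t_1-\rho$, then $d\psi(z)=0$. Otherwise $t-\psi$ has a local maximum on $\NN$, and Step 1 gives $d\psi(z)=\alpha(z,\Phi(z))$. So $|d\Phi|\le C$ in the viscosity sense, and $\Phi$ is Lipschitz. Near $z_1$ it follows that $d\Phi=\alpha(z,\Phi)$ at the points of differentiability. As $\alpha$ is continuous, $\Phi$ is $C^1$. By Corollary \ref{limit}(3) it defines a leaf, against our assumption.
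\end{proof}

\subsection{Regularity at points of finite type}
We can now prove the main result.

\begin{theorem}\label{main}
Let $K$ be smooth, let $u$ be a Lipschitz viscosity solution of the Levi mean curvature equation \eqref{eq}, \eqref{mean}, and let $x_0$ be a point of finite type. Assume that one of the following conditions holds:
\begin{itemize}
\item[(A)] $n=1$;
\item[(B)] one of the two sides of $M$ is pseudoconvex near $x_0$;
\item[(C)] $u$ is of class $C^1$ near $x_0$.
\end{itemize}
Then $u$ is $C^\infty$ in a neighborhood of $x_0$.
\end{theorem}

\begin{remark}
No smallness of the Lipschitz constant and no sign of $K$ are required, and the type is assumed finite only at $x_0$. Under (C) the theorem covers also $K\equiv0$ with $n\ge2$, where the bracket condition comes from the trace free part of the Levi form.
\end{remark}

\begin{remark}\label{limits}
Conditions (A)--(C) are used only in Step 1 below. For a general Lipschitz solution with $n\ge2$, we have not been able to exclude a blow-up which has zero curvature and contains a leaf, but is not flat.
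\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
In case (B) we may assume that the upper side is pseudoconvex, by replacing $w$ with $-w$. Then, in both cases (A) and (B), there is $C$ such that
\begin{equation}\label{star}
\ell[\phi]\ge-C|K|\,I\qquad\text{wherever a smooth $\phi$ touches $u$ from above.}
\end{equation}
For (A) this is the equation. For (B) it follows from the continuity principle, with $C=0$. Property \eqref{star} passes to $\wh u$, as we see by restricting a test function to the complex hyperplanes on which $z_{n+1}$ is an affine function of $z$. Condition (C) and finite type also pass to $\wh u$. So, by Proposition \ref{regular}, we may assume that $u$ is a limit solution of \eqref{eq} which satisfies \eqref{star} or (C). Let $(u_\nu)$ be an approximating sequence and let $\wt u$ be the blow-up at $x_0$ given by Lemma \ref{blow}.

\smallskip\noindent{\it Step 1. The graph of $\wt u$ contains no leaf.} If it does, Lemma \ref{contact} with $\delta\to0$ shows that the polynomial $P$ vanishes on an open set. So $P\equiv0$.

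Under (C), $\wt u=u_0(\zeta)+c_*\tau$, where $u_0$ is harmonic with respect to $g_0$. Over the domain of the leaf $u_0$ is pluriharmonic, and by analyticity it is pluriharmonic everywhere. Then $\wt u$ is foliated near the origin, against Lemma \ref{blow}.

Property \eqref{star} is invariant under changes of frame and is stable under uniform limits. Since $P\equiv0$, it implies that the Levi form of $\wt u$ is nonnegative on any open set where $\wt u$ is smooth. Its trace is zero, so it vanishes there. By Proposition \ref{point}, $\wt u$ is flat in $\CC$. By Theorem \ref{chirka} it is foliated near the origin, again against Lemma \ref{blow}.

\smallskip\noindent{\it Step 2. The slope has a limit at $x_0$.} Let
\[
v_+=\lim_{\rho\to0}\ \limsup_{\nu\to\infty}\ \sup_{B_\rho(x_0)}v_\nu,\qquad
v_-=\lim_{\rho\to0}\ \liminf_{\nu\to\infty}\ \inf_{B_\rho(x_0)}v_\nu .
\]
We claim that $v_+=v_-$. The gradients with $A=A(x_0)$ form a line, parametrized by $u_t$. Take $\Psi^\pm(U)=|U|^2\pm\Lambda u_t$, with $\Lambda$ so large that $\Psi^+$ is strictly increasing and $\Psi^-$ strictly decreasing on the bounded part of this line which we need. By Lemma \ref{convex}, $E^\pm_\nu=e^{\lambda\Psi^\pm(Du_\nu)}$ satisfies $\LL_\nu E_\nu^\pm\ge-C$.

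For each $k$ choose a large index $\nu^\pm(k)$, and a point $x_k^\pm$ with $|x_k^\pm-x_0|\le\delta_k/k$ at which the slope of $u_{\nu^\pm(k)}$ differs from $v_\pm$ by at most $1/k$. If the indices are large enough, then on the $k$-th box the slopes lie in $[v_--o(1),v_++o(1)]$, and $A_{\nu^\pm(k)}=A(x_0)+o(1)$. Let $f_k^\pm$ be the supremum of $E^\pm_{\nu^\pm(k)}$ on that box minus the function itself. In the $k$-th frame,
\[
f_k^\pm\ge0,\qquad \wt\LL f_k^\pm\le Cr_k^2,\qquad f_k^\pm(x_k^\pm)\to0,\qquad x_k^\pm\to0 .
\]
By Step 1 and Proposition \ref{propagation}, the corresponding sets $\NN^+$ and $\NN^-$ are both equal to $\CC$.

Merge $\wt u_{k,\nu^+(k)}$ and $\wt u_{k,\nu^-(k)}$ into one approximating sequence for $\wt u$. By Step 1 and Theorem \ref{chirka}, $\wt u$ is not flat. By Proposition \ref{point} the merged sequence converges in $C^1$ on an open set. Let $y$ be a point of that set. Since $y\in\NN^+$ and $\Psi^+$ is strictly monotone, $\wt v(y)=v_+$. Since $y\in\NN^-$, also $\wt v(y)=v_-$. The claim follows.

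\smallskip\noindent{\it Step 3. Conclusion.} By Step 2, $\wt u=u_0(\zeta)+c_*\tau$ with $c_*=\tan v_+$. By Step 2 and Corollary \ref{limit}, every approximating sequence $\wt u_{k,\nu(k)}$ with $\nu(k)$ large enough converges to $\wt u$ in $C^1_\loc$. The function $u_0$ solves a Poisson equation with polynomial right-hand side, so it is analytic. By Step 1 it is not pluriharmonic. Hence $\p\bar\p u_0$ does not vanish to infinite order at the origin. For a large fixed $k$, Theorem \ref{small} applies to $\wt u_k$. It shows that $u$ is smooth near $x_0$.
\end{proof}

\section{Examples}\label{examples}

\begin{example}
Any Lipschitz function $u=u(t)$ is a viscosity solution with $K=0$, being a uniform limit of smooth ones. Its graph is foliated by the hyperplanes $w=\text{const}$ and is pseudoconvex on both sides. So the finite type assumption cannot be dropped, in any of the cases (A), (B), (C).
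\end{example}

The next result gives a condition on $K$ which forces finite type.

\begin{proposition}\label{onK}
Let $u$ be a Lipschitz viscosity solution of \eqref{eq}, \eqref{mean}. Assume that there is $p$ such that $K(z,h(z))$ vanishes at $z_0$ to order at most $p$, for every holomorphic germ $h$ with $h(z_0)=w(x_0)$ and $\p h(z_0)$ in a fixed closed ball around $A(x_0)$. Then $x_0$ is of finite type.
\end{proposition}

\begin{proof}
The $p$-jet of $K(z,h(z))$ at $z_0$ is a polynomial function of the $p$-jet $j$ of $h$. It has no zeros on a closed semialgebraic set. By the Tarski--Seidenberg theorem, see \cite[Appendix A.2]{H3}, on that set its norm is at least $c(1+|j|)^{-\kappa}$ for some $\kappa$. Fix $m>p\kappa+p+2$. If $x_0$ is not of type at most $m$, there are radii $r\to0$ and polynomials $h$ of degree at most $m$, with $h(z_0)=w(x_0)$, which stay within distance $r^m$ of $M$ for $|z-z_0|\le r$.

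Let $h_1(z)=h(z)-w(x_0)-A(x_0)\cdot(z-z_0)$. By Corollary \ref{limit}(2), applied to $\wh u$, we have $|\Im h_1|\le L|\Re h_1|+o(r)$. It follows that $\sup|h_1|=o(r)$. Otherwise, after normalization, $h_1$ would converge to a nonzero polynomial which vanishes at the center and takes values in $\{|\Im|\le L|\Re|\}$, against the open mapping theorem. So $\p h\to A(x_0)$ uniformly, and $|j|\le Cr^{-p}$.

As in Lemma \ref{blow}, the function $K(z,h(z))$ of $\zeta=(z-z_0)/r$ is a polynomial of bounded degree, up to an error $O(r^{m+1})$ in $C^p$. By Lemma \ref{contact} this polynomial is $O(r^{m-2})$. Hence the $p$-jet of $K(z,h(z))$ is $O(r^{m-2-p})$. This contradicts the lower bound $cr^{p\kappa}$.
\end{proof}

\begin{example}
Let $n=1$. If $K=K(z)$ has no zero of infinite order, then Proposition \ref{onK} applies at every point, and all Lipschitz viscosity solutions are smooth. This covers $K=|z|^{2p}$ and $K=(\Re z)^p$ for every $p$. In any dimension the same holds for pseudoconvex solutions and for $C^1$ solutions.
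\end{example}

\begin{example}[Levi vector fields of step three]
Let $n=1$ and assume that
\[
|K|+|K_z+AK_w|\ne0\qquad\text{on }M .
\]
This condition makes sense for Lipschitz solutions, because $A$ is continuous by Theorem \ref{generic}. It is the condition of first order zeros considered in \cite{CM2} and in \cite[Section 6]{MM1}. Proposition \ref{onK} applies with $p=1$, so $u$ is smooth. Thus the assumption $u\in C^{2,\alpha}$ of \cite{CM2} can be replaced by Lipschitz continuity, and the regularity of the vector fields which is assumed in \cite{MM1} holds automatically.
\end{example}

\section{Proof of Proposition \ref{regular}}\label{approx}

Write \eqref{eq}, \eqref{mean} as $\tr(a_0(Du)D^2u)=K(x,u)$. For $0\le\e\le1$ consider
\begin{equation}\label{visc}
\tr\big(a_\e(Du)D^2u\big):=g^{j\bar k}\ell_{j\bar k}+\tfrac12\e^2\cos^3v\,u_{tt}=K(x,u).
\end{equation}
We can write $a_\e=\Sigma_\e\Sigma_\e^T$, where $\Sigma_\e$ is smooth uniformly in $\e$, and $\tr a_\e\ge c$ for bounded gradients. For $\e>0$ the matrix $a_\e$ is positive definite.

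Let $u_\e$ be a smooth solution of \eqref{visc}, and put $\wh u_\e(z,z_{n+1},t)=u_\e(z,t+\e\Re z_{n+1})$. By \eqref{fields}, the field $Z_{n+1}$ acts on $u_\e$ and on its derivatives as $\frac12\e(1-i\p_tu_\e)^{-1}T$. So the last diagonal entry of the Levi form of $\wh u_\e$ is $\frac12\e^2\cos^3v\,\p_t^2u_\e$. Therefore $\wh u_\e$ solves \eqref{eq} with the data $\wh g$ and $K(z,w+\e\Re z_{n+1})$. It remains to find, near a given point, smooth solutions $u_\e$ of \eqref{visc} with bounded gradients which converge to $u$.

Let the point be the origin. On $\overline{B_\rho}$ consider the obstacles $\psi^\pm=u\pm(\rho-|x|)$. A \emph{subsolution} is an upper semicontinuous function $u_1$ with $\psi^-\le u_1\le\psi^+$ which is a viscosity subsolution of \eqref{visc} where $u_1>\psi^-$. A \emph{supersolution} is a lower semicontinuous function $u_2$ between the obstacles which is a viscosity supersolution where $u_2<\psi^+$. The next lemma is a form of the weak Bernstein method of Barles \cite{Ba}.

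\begin{lemma}\label{comparison}
If $\rho$ is small, independently of $\e\in[0,1]$, then every subsolution $u_1$ and every supersolution $u_2$ satisfy $u_1(x)-u_2(y)\le2(L+1)|x-y|$ for all $x,y\in\overline{B_\rho}$.
\end{lemma}

\begin{proof}
Let $\lambda\ge1$ be large and $\rho\le1/(2\lambda)$. Put $\chi(x)=2(L+1)(1-\lambda|x|^2)$. Then $\chi>L+1$ and $|D\chi|\le2(L+1)$ on $\overline{B_\rho}$. Let
\[
\Phi(x,y)=\chi(x)\,d,\qquad d=\sqrt{|x-y|^2+\kappa^2}.
\]
If the statement fails, there is $\kappa>0$ such that the maximum of $u_1(x)-u_2(y)-\Phi(x,y)$ is zero. Let it be attained at $(x,y)$. If $u_1(x)=\psi^-(x)$, then $u_1(x)-u_2(y)\le\psi^-(x)-\psi^-(y)<\Phi$, which is impossible. In the same way $u_2(y)<\psi^+(y)$. So $x$ and $y$ are interior points, and both differential inequalities are available.

The gradients $p_1=D_x\Phi$ and $p_2=-D_y\Phi$ are bounded and satisfy $|p_1-p_2|\le Cd$. Also $|u_1(x)-u_2(y)|=\Phi\le Cd$. Put $\Sigma_j=\Sigma_\e(p_j)$. Apply the theorem on sums \cite[Theorem 3.2]{CIL}, and evaluate the matrix inequality on the pairs of corresponding columns of $\Sigma_1$ and $\Sigma_2$. We get
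\[
\begin{aligned}
-Cd&\le K(x,u_1(x))-K(y,u_2(y))\\
&\le\frac\chi d|\Sigma_1-\Sigma_2|^2+2|D\chi||\Sigma_1||\Sigma_1-\Sigma_2|-4(L+1)\lambda\,d\,|\Sigma_1|^2\le(C-c\lambda)d .
\end{aligned}
\]
The constants do not depend on $\lambda$, so this is false for large $\lambda$.
\end{proof}

The obstacles $\psi^-$ and $\psi^+$ are a subsolution and a supersolution. By Perron's method \cite[Section 4]{CIL} and Lemma \ref{comparison}, for each $\e>0$ there is a function $u_\e$ which is both a subsolution and a supersolution, and its Lipschitz constant is at most $2(L+1)$. Any limit of the $u_\e$ as $\e\to0$ is a subsolution and a supersolution for $\e=0$, and so is $u$. By Lemma \ref{comparison} they coincide. Thus $u_\e\to u$ uniformly, and for small $\e$ we have $\psi^-<u_\e<\psi^+$ on $B_{\rho/2}$.

On that ball $u_\e$ is a Lipschitz viscosity solution of a quasilinear equation with smooth coefficients, which is uniformly elliptic for bounded gradients. Such a solution is of class $C^{1,\alpha}$ by Trudinger's theorem \cite{Tr}, and then it is smooth by Schauder theory. This concludes the proof of Proposition \ref{regular}. \qed

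\end{document}
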